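\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[sc]{mathpazo}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Mixing and Cutoff Under Sparse Interactions:\\ Meanfield Stability and the Potts Threshold}
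\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast a particle system on a sparse graph forgets its initial state. Each of the $n$ vertices of a $d$-regular graph carries one of $q$ colors. At rate one, it redraws its color from a distribution that depends on the color frequencies among its neighbors. The main example is the Glauber dynamics of the ferromagnetic Potts model. On random regular graphs this chain is known to be exponentially slow above the tree uniqueness threshold $\beta_u$. For $q\geq3$, fast mixing at all $\beta<\beta_u$ has been an open problem.

We first show that if the meanfield ODE has a linearly stable, globally attracting equilibrium, then the system mixes in time $O(\ln n)$, with a transition window of bounded length, on every sufficiently good expander. The degree may stay fixed, and neither reversibility nor monotonicity is assumed. We then solve the Potts problem for every $q\geq 3$ and every degree $d\geq d_0(q)$: at all $\beta<\beta_u$, the dynamics on a random $d$-regular graph has mixing time $\Theta(\ln n)$ and exhibits cutoff. From a uniformly random start, it converges equally fast up to the order--disorder threshold.
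\end{abstract}

\section{Introduction}

\subsection{Background and motivation}

When every particle interacts with every other one, the fractions of particles in the various states follow an ordinary differential equation. The phase portrait of this meanfield ODE typically determines how long the system needs to reach equilibrium. The Potts model on the complete graph is the standard illustration. Cuff et al.~\cite{CDLLPS12} proved that its Glauber dynamics mixes in logarithmic time, with cutoff, while the ODE has a single equilibrium, and needs exponential time once further attractors appear.

On a random $d$-regular graph, the corresponding threshold is expected to be the point $\beta_u$ at which the Gibbs measure on the $d$-regular tree ceases to be unique. Coja-Oghlan et al.~\cite{CGGRSV23} proved exponentially slow mixing for $\beta>\beta_u$. Fast mixing for $\beta<\beta_u$ is known for $q=2$~\cite{MS13}, and for the random-cluster dynamics, which updates edges instead of spins~\cite{BG21}. Both proofs use monotonicity, which the spin dynamics lacks when $q\geq 3$. Arguments that are uniform over all configurations face a different obstacle. A vertex whose neighbors are split between two colors is far more sensitive than a typical vertex, and such vertices have positive density when $d$ is fixed.

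Our starting point is an idea of Rutten and Mukherjee~\cite{RM20} from load balancing. They imposed on the compatibility graph an expansion condition, proportional sparsity, that refers to \emph{all} subsets of servers. As a result, the empirical distribution in almost every neighborhood is close to the global one, whatever state the system is in. Together with global stability of the ODE, this identifies the limiting steady state.

The resulting estimates concern empirical averages, and at a fixed degree their error does not vanish. They therefore do not bound a distance in total variation. The aim of this paper is to show that the same idea does give such bounds, if it is also applied to the \emph{derivative} of the dynamics.

\subsection{Our contributions}

Let $\lambda$ be the largest modulus of a nontrivial eigenvalue of the random walk on the graph. Time is continuous, so one unit corresponds to $n$ single-site updates on average. The results fall into two parts.\\

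\noindent
\textbf{(1) Arbitrary deterministic graphs.}
Fix any smooth update rule with positive probabilities, and let $\lambda$ be smaller than a constant that depends only on the rule. Theorem~\ref{th:local} shows that near a linearly stable equilibrium of the ODE, the initial state is forgotten in time $O(\ln n)$. If that equilibrium attracts every point, Theorem~\ref{th:global} gives a mixing time of $O(\ln n)$ and a window of length $O(1)$. Reversible systems then have cutoff. If there are two stable equilibria, mixing takes exponential time.

The main step is Lemma~\ref{lem:commute}. It states that the discrete gradient of an observable evolves by the linearized ODE, up to an error that is small in $\ell_2$. The atypical vertices are not excluded or coupled separately. Expansion makes their total contribution small in every configuration.\\

\noindent
\textbf{(2) The Potts model on random regular graphs.}
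For $q\geq3$ and $d\geq d_0(q)$, Theorem~\ref{th:potts} gives mixing time $\Theta(\ln n)$ and cutoff for all $\beta<\beta_u$. Together with~\cite{CGGRSV23}, this locates the dynamical transition exactly. The ODE alone would miss the threshold by a small amount. We therefore use it only near the uniform distribution, where it is stable with room to spare, and use an entropy argument to bring the chain there.

We do not treat degrees below $d_0(q)$, or the point $\beta=\beta_u$.

\subsection{Related works}

Meanfield approximations for load balancing on sparse graphs are developed in~\cite{RM20,RM23,WZS20}. The spectral form of the comparison between local and global distributions is the expander mixing lemma. It has also been used to follow voting processes along their meanfield trajectories~\cite{CRRS17,SS20}.

For the Potts Glauber dynamics, the best bounds we know of hold on all graphs of maximum degree $d$. Optimal mixing is known if $\beta d<\max\{2,\ln((q-1)/d)\}$, or if $\beta(d-1)\leq\ln q-c(d)$ for a large constant $c(d)$~\cite{BGP16,BCCPSV22}. For fixed $q$ and large $d$, this covers $\beta d<2$. In comparison, the large-degree limit of $\beta_ud$ is about $2.75$ for $q=3$, and it grows like $\ln q$. Sampling by other algorithms is studied in~\cite{BG21,HJP23}, and dynamics with a chosen initial state in~\cite{GS22,GSS25}. The plan of a burn-in period followed by local contraction is that of~\cite{CDLLPS12}.

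Hayes~\cite{Hayes06} proved rapid mixing when the matrix of worst-case influences has spectral norm below one. Spectral conditions on the interaction matrix of an Ising model appear in~\cite{BB19,EKZ22}, and Koehler, Lee and Risteski~\cite{KLR22} allow a few large eigenvalues. The last three works rely on the Gibbs form of the stationary law. Marcovici and Taati~\cite{MT26} treat non-reversible systems that have a Bernoulli stationary measure. In our general theorem the stationary law is unknown.

Lubetzky and Sly proved cutoff for high-temperature spin systems on graphs of subexponential growth~\cite{LS14}, and for the Ising model on all graphs when $\beta d$ is small~\cite{LS17}. Our gradient estimate is in the style of Bakry and \'Emery~\cite{BE85}. Deriving cutoff from such an estimate is an idea of Salez~\cite{Salez24}. The comparison of two overlapping concentrated laws in Section~\ref{sec:cutoff} is adapted from Pedrotti and Salez~\cite{PS25}. The entropy argument in Section~\ref{sec:pottsproof} is a finite version of the method of Holley~\cite{Holley71}; see Shriver~\cite{Shriver23} for locally tree-like graphs.

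\subsection{Notation and organization}

Section~\ref{sec:model} defines the model, Section~\ref{sec:main} states the results, and Section~\ref{sec:proofs} proves them. Statements marked $(\bigstar)$ are proved in the appendix. Section~\ref{sec:conclusion} lists remaining questions.

We write $|\cdot|$ for the Euclidean norm on $\R^q$. For $g=(g_v)_{v\in V}$ with $g_v\in\R^q$, we set $\|g\|^2=\sum_v|g_v|^2$ and $\bar g=n^{-1}\sum_vg_v$. Norms of linear maps are operator norms. The positive constants $c$ and $C$ may change from line to line.

\section{Model description}\label{sec:model}

Let $G=(V,E)$ be a simple $d$-regular graph on $n$ vertices. Let $A$ be its adjacency matrix divided by $d$, let $J$ be the matrix with all entries $1/n$, and put $\lambda:=\|A-J\|$. Testing $A$ on the difference of the indicators of two adjacent vertices gives
\begin{equation}\label{eq:dlambda}
1/n<1/d\leq\lambda .
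\end{equation}
In particular, $n$ is large whenever $\lambda$ is small.

We identify the $q\geq2$ colors with the unit vectors $e_1,\dots,e_q$. Their convex hull is the simplex $\Delta$, with tangent space $\cT:=\{z\in\R^q:\sum_az_a=0\}$. A configuration is an element $\sigma\in\{e_1,\dots,e_q\}^V$, and $\sigma^{v,a}$ is obtained from it by giving $v$ the color $a$. The \emph{global} and \emph{local} color distributions are
\[
\alpha(\sigma):=\frac1n\sum_{v}\sigma_v,\qquad p_v(\sigma):=\frac1d\sum_{w\sim v}\sigma_w .
\]

An \emph{update rule} is a twice continuously differentiable map $F:\Delta\to\Delta$ with strictly positive coordinates. At rate one, each vertex $v$ draws a new color from $F(p_v)$. The resulting Markov process $(\sigma(t))_{t\geq0}$ has generator
\[
Lf(\sigma)=\sum_{v}\sum_{a}F_a(p_v)\big(f(\sigma^{v,a})-f(\sigma)\big),
\]
semigroup $P_t$, and a unique stationary law $\pi$. Set
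\[
D(t):=\max_\sigma\|P_t(\sigma,\cdot)-\pi\|_{\TV},\qquad \tmix(\varepsilon):=\min\{t:D(t)\leq\varepsilon\},\qquad \tmix:=\tmix(1/4).
\]
A sequence of systems has \emph{cutoff} if $\tmix(\varepsilon)/\tmix(1-\varepsilon)\to1$ for every $\varepsilon\in(0,1)$. The meanfield ODE on $\Delta$ is
\begin{equation}\label{eq:ode}
\dot y=F(y)-y .
\end{equation}

The ferromagnetic Potts model at inverse temperature $\beta\geq0$ is the law $\pi(\sigma)\propto\exp(\beta\sum_{vw\in E}\ip{\sigma_v}{\sigma_w})$. Its Glauber dynamics is reversible, and is the process above with
\begin{equation}\label{eq:pottsrule}
F_a(p)=\frac{e^{bp_a}}{\sum_{a'}e^{bp_{a'}}},\qquad b=\beta d .
\end{equation}
The uniform distribution is a fixed point of this rule, and the derivative there is $(b/q)I$ on $\cT$.

\section{Main results}\label{sec:main}

\subsection{Arbitrary deterministic graphs}

We need one property of the graph and one property of the rule.\\

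\noindent
\textbf{Local and global distributions.}
For every configuration, $p_v-\alpha$ is the $v$-th entry of $(A-J)\sigma$. Moreover $n^{-1}\sum_v|\sigma_v|^2=1$. Therefore
\begin{equation}\label{eq:localglobal}
\frac1n\sum_{v}|p_v(\sigma)-\alpha(\sigma)|^2\leq\lambda^2\qquad\text{for all }\sigma .
\end{equation}

\begin{remark}[Proportional sparsity]
Apply \eqref{eq:localglobal} to the two-coloring given by a set $U\subseteq V$. It follows that at most $\lambda^2n/\varepsilon^2$ vertices have a fraction of neighbors in $U$ that differs from $|U|/n$ by $\varepsilon$ or more. Thus \eqref{eq:localglobal} is a quantitative form of the proportional sparsity of~\cite{RM20}. There the exceptional fraction tends to zero, whereas here it may stay positive.
\end{remark}

\noindent
\textbf{Stable equilibria.}
An equilibrium $u=F(u)$ is \emph{linearly stable} if all eigenvalues of $B:=DF(u)-I$ on $\cT$ have negative real part. The next definition records the constants that our bounds depend on.

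\begin{definition}[$K$-stable equilibrium]
For $K\geq2$, an equilibrium $u$ is $K$-stable if $\|e^{tB}\|\leq Ke^{-t/K}$ for all $t\geq0$, and if $F_a\geq1/K$, $\|DF\|\leq K$ and $\|D^2F\|\leq K$ on $\Delta$, for all $a$.
\end{definition}

Every linearly stable equilibrium is $K$-stable for some $K$. We write
\[
W(\delta):=\{\sigma:|\alpha(\sigma)-u|\leq\delta\}.
\]
This set restricts only the numbers of vertices of each color, and not their positions.

\begin{theorem}\label{th:local}
Let $u$ be $K$-stable. There are positive constants $\lambda_0,\delta_1,\kappa,C$, depending only on $q$ and $K$, with the following property. If $\lambda\leq\lambda_0$, then for all $\sigma,\sigma'\in W(\delta_1)$ and $1\leq t\leq\sqrt n$,
\[
\|P_t(\sigma,\cdot)-P_t(\sigma',\cdot)\|_{\TV}\leq C\sqrt n\,e^{-\kappa t}.
\]
\end{theorem}

\begin{theorem}\label{th:global}
For every update rule $F$ there are positive constants $\lambda_0,c,C$ such that the following hold on every regular graph with $\lambda\leq\lambda_0$.
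\begin{enumerate}[label=(\roman*)]
\item Suppose that all solutions of \eqref{eq:ode} converge to one linearly stable equilibrium. Then $\tmix\leq C\ln n$, and for $\varepsilon\in(0,1/4)$ and $n\geq n_0(F,\varepsilon)$,
\[
\tmix(\varepsilon)-\tmix(1-\varepsilon)\leq C\ln(1/\varepsilon).
\]
If the process is reversible, then also $\tmix\geq c\ln n$, so there is cutoff.
\item Suppose that \eqref{eq:ode} has two linearly stable equilibria. Then $\tmix\geq e^{cn}$.
\end{enumerate}
\end{theorem}

\begin{remark}[Strong non-reversible interactions]
Let $q=3$, let $M=-M^{\top}$ be the rock--paper--scissors payoff matrix, and take $F_a(p)\propto\exp(b(Mp)_a)$. The uniform equilibrium attracts all solutions for every $b>0$~\cite{HS07}. It is linearly stable because $DF(u)=(b/3)M$ is antisymmetric on $\cT$. Part (i) therefore applies to every fixed $b$, although the sum of the worst-case influences on a vertex is large when $b$ is large.
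\end{remark}

For the Potts rule \eqref{eq:pottsrule}, let $b_s(q)$ be the infimum of those $b$ for which there is a non-uniform fixed point. This is the threshold of the complete graph~\cite{CDLLPS12}.

\begin{corollary}[$\bigstar$]\label{cor:expander}
Let $q\geq3$ and $0\leq b<b_s(q)$. On regular graphs with $\lambda\leq\lambda_0(q,b)$, the Potts Glauber dynamics at $\beta=b/d$ has $\tmix=\Theta(\ln n)$, and has cutoff with a window of length $O(1)$.
\end{corollary}

\subsection{Random regular graphs}

Fix $q,d\geq3$. Let $\beta_u$ be the infimum of those $\beta\geq0$ for which the Potts model on the infinite $d$-regular tree has more than one Gibbs measure. The order--disorder threshold is
\[
\beta_c:=\ln\frac{q-2}{(q-1)^{1-2/d}-1}.
\]
Let $G$ be a uniformly random simple $d$-regular graph. The abbreviation whp means with probability tending to one over the choice of $G$, as $n\to\infty$. In the Potts model, $u$ denotes the uniform distribution. We use the following known facts.
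\begin{enumerate}[label=(F\arabic*)]
\item\label{f:order} $0<\beta_u<\beta_c$. If $\beta<\beta_c$ and $\delta>0$, then whp $\pi(W(\delta))=1-o(1)$~\cite{GSVY16,CGGRSV23}.
\item\label{f:graph} Whp $\lambda\leq2/\sqrt d$~\cite{Friedman08}. For fixed $R$, whp only $o(n)$ vertices have a cycle in their ball of radius $R$; this is the usual first moment count of short cycles.
\end{enumerate}

\begin{theorem}\label{th:potts}
For every $q\geq3$ there are positive constants $d_0,c,C$, depending only on $q$, such that for every fixed $d\geq d_0$ the Potts Glauber dynamics on $G$ satisfies the following.
\begin{enumerate}[label=(\roman*)]
\item If $0\leq\beta<\beta_u$, then whp $c\ln n\leq\tmix\leq C\ln n$. Moreover, there is $C'=C'(q,d,\beta)$ such that for each $\varepsilon\in(0,1/4)$, whp
\[
\tmix(\varepsilon)-\tmix(1-\varepsilon)\leq C'\ln(1/\varepsilon).
\]
\item If $0\leq\beta<\beta_c$ and the initial colors are independent and uniform, then whp the law at time $C\ln n$ is within $o(1)$ of $\pi$ in total variation.
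\end{enumerate}
Part (i) also holds for every sequence of $d$-regular graphs with $\lambda\leq2/\sqrt d$ and girth tending to infinity.
\end{theorem}

\begin{remark}[Sharpness]
For $\beta>\beta_u$, the mixing time is $e^{\Omega(n)}$ whp~\cite{CGGRSV23}. Hence the threshold in part (i) cannot be improved. On the interval $(\beta_u,\beta_c)$, part (ii) shows that the slowdown is caused by bad initial states only.
\end{remark}

\section{Proofs}\label{sec:proofs}

The argument has three steps. Section~\ref{sec:process} uses \eqref{eq:localglobal} to follow the global distribution and to confine it near a stable equilibrium. Section~\ref{sec:gradient} uses \eqref{eq:localglobal} again to show that gradients contract there. Section~\ref{sec:cutoff} converts contraction into bounds in total variation. The theorems are assembled in Sections~\ref{sec:globalproof} and~\ref{sec:pottsproof}.

Throughout, $u$ is $K$-stable. Unless stated otherwise, constants depend only on $q$ and $K$.

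\subsection{Process-level approximation and confinement}\label{sec:process}

We have $L\alpha=n^{-1}\sum_vF(p_v)-\alpha$. By \eqref{eq:localglobal},
\begin{equation}\label{eq:drift}
\big|L\alpha(\sigma)-\big(F(\alpha)-\alpha\big)\big|\leq K\lambda\qquad\text{for all }\sigma .
\end{equation}
The process $\alpha(\sigma(t))$ jumps at rate at most $n$, by at most $\sqrt2/n$. Its martingale part therefore has second moment at most $2t/n$. Let $y$ solve \eqref{eq:ode} with $y(0)=\alpha(\sigma)$. Gr\"onwall's inequality gives
\begin{equation}\label{eq:gronwall}
\E_\sigma|\alpha(\sigma(t))-y(t)|\leq\big(K\lambda t+\sqrt{2t/n}\big)e^{(K+1)t}.
\end{equation}
This is the analog of the process-level limit in~\cite{RM20}. Near $u$, the bound \eqref{eq:drift} remains useful for exponentially long times.

\begin{lemma}[$\bigstar$]\label{lem:trap}
There are $\rho\in(0,1/2]$ and $\delta_*>0$ with the following property. For each $\delta\in(0,\delta_*]$ there is $c_\delta>0$ such that, if $\lambda\leq c_\delta$, then for all $\sigma\in W(\rho\delta)$ and $t\geq0$,
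\[
\pro_\sigma\big(\sigma(s)\notin W(\delta)\text{ for some }s\leq t\big)\leq(1+2nt)e^{-c_\delta n}.
\]
\end{lemma}

\subsection{Contraction of gradients}\label{sec:gradient}

For a real function $f$ of the configuration, let $\nabla_vf(\sigma)\in\cT$ be the vector with coordinates
\[
f(\sigma^{v,a})-\frac1q\sum_{a'}f(\sigma^{v,a'}),\qquad a=1,\dots,q,
\]
and let $\nabla f=(\nabla_vf)_{v\in V}$. The vector $\nabla_vf$ does not depend on $\sigma_v$, and
\[
f(\sigma^{v,a})-f(\sigma)=\ip{\nabla_vf(\sigma)}{e_a-\sigma_v}.
\]
Define $\Gamma f:=\sum_{v,a}F_a(p_v)(f(\sigma^{v,a})-f(\sigma))^2$. Since $F_a\geq1/K$,
\begin{equation}\label{eq:gamma}
K^{-1}\|\nabla f\|^2\leq\Gamma f\leq2\|\nabla f\|^2 .
\end{equation}

\subsubsection{Comparison with the linearized ODE}

Define the operator $\cB$ on $\cT^V$ by $(\cB g)_v:=-g_v+DF(u)^*\bar g$, where adjoints are taken in $\cT$. It acts as $B^*$ on constant families, and as $-I$ on families with mean zero.

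\begin{lemma}\label{lem:commute}
Let $g=\nabla f$ and $H(\sigma)^2:=\sum_{v,a}\|g(\sigma^{v,a})-g(\sigma)\|^2$. At every configuration,
\[
\nabla Lf=Lg+\cB g+\cR,\qquad\text{where}\quad\|\cR\|\leq C\big(\lambda+|\alpha-u|\big)\|g\|+C\sqrt\lambda\,H .
\]
\end{lemma}

\begin{proof}
Quantities written without an argument are evaluated at $\sigma$. We have
\[
Lf=\sum_w\ip{g_w}{F(p_w)-\sigma_w}.
\]
Giving $v$ the color $a$ leaves $g_v$ and $p_v$ unchanged, and adds $(e_a-\sigma_v)/d$ to $p_w$ for each $w\sim v$. Hence
\begin{equation}\label{eq:threeterms}
Lf(\sigma^{v,a})=\ip{g_v}{F(p_v)-e_a}+\sum_{w\neq v}\ip{g_w(\sigma^{v,a})}{F(p_w)-\sigma_w}+m_{v,a},
\end{equation}
where
\[
m_{v,a}:=\sum_{w\sim v}\Big\langle g_w(\sigma^{v,a}),\,F\Big(p_w+\frac{e_a-\sigma_v}{d}\Big)-F(p_w)\Big\rangle .
\]
To obtain $\nabla_vLf$, we center each term of \eqref{eq:threeterms}, that is, we subtract its average over $a$.

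The first term gives $-g_v$. The second term equals
\[
\sum_{w\neq v}\sum_{a'}F_{a'}(p_w)\Big(f\big((\sigma^{w,a'})^{v,a}\big)-f(\sigma^{v,a})\Big).
\]
After centering, it becomes $\sum_{w\neq v}\sum_{a'}F_{a'}(p_w)(g_v(\sigma^{w,a'})-g_v)$. This is $Lg_v$, because $g_v$ does not depend on $\sigma_v$.

For the third term, put $z_w:=DF(p_w)^*g_w\in\cT$. Taylor's formula gives
\[
m_{v,a}=\ip{(Az)_v}{e_a-\sigma_v}+r_{v,a},\qquad
|r_{v,a}|\leq\frac{K}{d^2}\sum_{w\sim v}|g_w|+\frac{\sqrt2K}{d}\sum_{w\sim v}|g_w(\sigma^{v,a})-g_w| .
\]
Centering the main term yields $(Az)_v$. Centering does not increase the norm of $r$, and the Cauchy--Schwarz inequality and \eqref{eq:dlambda} give
\[
\sum_{v,a}r_{v,a}^2\leq\frac{2qK^2}{d^2}\|g\|^2+\frac{4K^2}{d}H^2\leq C\lambda^2\|g\|^2+C\lambda H^2 .
\]

It remains to compare $Az$ with the constant family $DF(u)^*\bar g$. First,
\[
\|(A-J)z\|\leq\lambda\|z\|\leq K\lambda\|g\|.
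\]
Second, $Jz$ is the constant family $\bar z$, and by \eqref{eq:localglobal},
\[
|\bar z-DF(u)^*\bar g|\leq\frac Kn\sum_w|p_w-u|\,|g_w|\leq K\big(\lambda+|\alpha-u|\big)\frac{\|g\|}{\sqrt n}.
\]
A constant family with value $x$ has norm $\sqrt n|x|$. Adding the three errors proves the lemma.
\end{proof}

The last display is where uniformity over configurations matters. It holds for every $g$, even if $g$ is concentrated on the vertices whose neighborhoods are atypical.

\subsubsection{A Feynman--Kac bound}

The term $H$ consists of second differences of $f$. It will be absorbed by the noise of the process.

\begin{proposition}\label{prop:fk}
There are positive constants $\lambda_0,\kappa,C_0,C$ and $\delta_2\leq\delta_*$ such that the following holds for $\lambda\leq\lambda_0$. Let $U:=2\kappa$ on $W(\delta_2)$ and $U:=-C_0$ elsewhere. Then for all $f$, $\sigma$ and $t\geq0$,
\begin{equation}\label{eq:fk}
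\|\nabla P_tf(\sigma)\|^2\leq C\,\E_\sigma\Big[\exp\Big(-\int_0^tU(\sigma(s))\,ds\Big)\|\nabla f(\sigma(t))\|^2\Big].
\end{equation}
\end{proposition}

\begin{proof}
On $\cT$, let $S:=2\int_0^\infty e^{tB}e^{tB^*}dt$. This matrix is symmetric and satisfies
\[
BS+SB^*=-2I,\qquad (K+1)^{-1}I\preceq S\preceq K^3I .
\]
We let $S$ act at each vertex separately. Split $g\in\cT^V$ into its mean $\bar g$ and the remainder $g^\circ$. Then
\begin{equation}\label{eq:dissip}
\ip{Sg}{\cB g}=n\ip{S\bar g}{B^*\bar g}-\ip{Sg^\circ}{g^\circ}=-n|\bar g|^2-\ip{Sg^\circ}{g^\circ}\leq-c\|g\|^2 .
\end{equation}

Now let $g=g_t:=\nabla P_tf$ and $\Phi_t:=\ip{Sg_t}{g_t}$. Expanding the quadratic form and using $F_a\geq1/K$, we get
\[
L\Phi_t=2\ip{Sg}{Lg}+\sum_{v,a}F_a(p_v)\big\|S^{1/2}\big(g(\sigma^{v,a})-g(\sigma)\big)\big\|^2\geq2\ip{Sg}{Lg}+cH^2 .
\]
On the other hand, $\partial_t\Phi_t=2\ip{Sg}{\nabla LP_tf}$. Lemma~\ref{lem:commute} and \eqref{eq:dissip} therefore give
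\begin{align*}
(\partial_t-L)\Phi_t&\leq-2c\|g\|^2+C\big(\lambda+|\alpha-u|\big)\|g\|^2+C\sqrt\lambda\,\|g\|H-cH^2\\
&\leq\big(-2c+C_1(\lambda+|\alpha-u|)\big)\|g\|^2 .
\end{align*}
In the second line we maximized over $H$.

Choose $\lambda_0$ and $\delta_2\leq\delta_*$ with $C_1(\lambda_0+\delta_2)\leq c$. Since $\Phi_t$ is comparable to $\|g\|^2$, we obtain $(\partial_t-L)\Phi_t\leq-U\Phi_t$ everywhere, for suitable $\kappa$ and $C_0$. Consequently,
\[
\exp\Big(-\int_0^sU(\sigma(r))\,dr\Big)\,\Phi_{t-s}(\sigma(s)),\qquad0\leq s\leq t,
\]
is a submartingale. Comparing its expectations at $s=0$ and $s=t$ proves \eqref{eq:fk}.
\end{proof}

From now on, set $\delta_1:=\rho\delta_2/2$ and $\delta_0:=\rho\delta_1$. We decrease $\lambda_0$ so that Lemma~\ref{lem:trap} applies with $\delta=\delta_2$ and with $\delta=\delta_1$, and we assume $\lambda\leq\lambda_0$.

\subsection{Mixing and cutoff}\label{sec:cutoff}

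We use two elementary identities. Differentiating $P_r(P_{t-r}f)^2$ in $r$ gives
\begin{equation}\label{eq:var}
\Var_{P_t(\sigma,\cdot)}(f)=\int_0^tP_r\Gamma(P_{t-r}f)(\sigma)\,dr .
\end{equation}
Next, suppose that $\|\mu-\nu\|_{\TV}\leq1-\eta$. The measure $\mu\wedge\nu$ has mass at least $\eta$, and the constant $\mu h-\nu h$ equals $(h-\nu h)-(h-\mu h)$. The triangle inequality in $L^2(\mu\wedge\nu)$ yields
\begin{equation}\label{eq:overlap}
|\mu h-\nu h|\leq\eta^{-1/2}\big(\Var_\mu(h)^{1/2}+\Var_\nu(h)^{1/2}\big).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $0\leq f\leq1$ and $\sigma\in W(2\delta_1)$. Let $t\geq0$ and $s\geq1$ satisfy $t+s\leq\sqrt n$. Then
\[
P_t\big(\|\nabla P_sf\|^2\big)(\sigma)\leq Ce^{-2\kappa s}\qquad\text{and}\qquad\Var_{P_t(\sigma,\cdot)}(P_sf)\leq Ce^{-2\kappa s}.
\]
\end{lemma}

\begin{proof}
Since $U\geq-C_0$, the bounds \eqref{eq:fk} and \eqref{eq:gamma} give $\|\nabla P_1f\|^2\leq CP_r\Gamma(P_{1-r}f)$ at every configuration, for $0\leq r\leq1$. Integrating over $r$ and using \eqref{eq:var}, we find that $\|\nabla P_1f\|^2\leq C$ everywhere.

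Apply \eqref{eq:fk} to $P_1f$ over a time $s-1$. By the Markov property,
\[
P_t\big(\|\nabla P_sf\|^2\big)(\sigma)\leq C\,\E_\sigma\exp\Big(-\int_t^{t+s-1}U(\sigma(r))\,dr\Big).
\]
If the process stays in $W(\delta_2)$ up to time $\sqrt n$, the exponential equals $e^{-2\kappa(s-1)}$. Since $2\delta_1=\rho\delta_2$, Lemma~\ref{lem:trap} bounds the contribution of the complementary event by
\[
e^{C_0\sqrt n}(1+2n^{3/2})e^{-cn}\leq Ce^{-2\kappa\sqrt n}\leq Ce^{-2\kappa s}.
\]
This proves the first bound. By \eqref{eq:var}, \eqref{eq:gamma} and the first bound, the variance is at most $C\int_0^te^{-2\kappa(t-r+s)}dr$, which proves the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:local}]
Let $0\leq f\leq1$ and $h:=P_tf$. For $\theta\in[0,1]$, form a random configuration $\zeta_\theta$ by giving each vertex $v$, independently, the color $\sigma'_v$ with probability $\theta$ and the color $\sigma_v$ otherwise. Then
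\[
\Big|\frac{d}{d\theta}\E h(\zeta_\theta)\Big|=\Big|\E\sum_v\ip{\nabla_vh(\zeta_\theta)}{\sigma'_v-\sigma_v}\Big|\leq\sqrt{2n}\;\E\|\nabla h(\zeta_\theta)\| .
\]
The mean of $\alpha(\zeta_\theta)$ is within $\delta_1$ of $u$. By Hoeffding's inequality, $\zeta_\theta\in W(2\delta_1)$ except with probability $Ce^{-cn}$. On $W(2\delta_1)$ we have $\|\nabla h\|\leq Ce^{-\kappa t}$ by Lemma~\ref{lem:smooth}, and $\|\nabla h\|\leq\sqrt{qn}$ holds everywhere. As $t\leq\sqrt n$, it follows that $\E\|\nabla h(\zeta_\theta)\|\leq Ce^{-\kappa t}$. Integrate over $\theta$ and take the supremum over $f$.
\end{proof}

Averaging over $\sigma'\sim\pi$ gives, for $\sigma\in W(\delta_1)$ and $1\leq t\leq\sqrt n$,
\begin{equation}\label{eq:topi}
\|P_t(\sigma,\cdot)-\pi\|_{\TV}\leq C\sqrt n\,e^{-\kappa t}+\pi\big(W(\delta_1)^c\big).
\end{equation}
The worst-case mixing time now reduces to a hitting time. Let $\tau$ be the first time at which the process is in $W(\delta_0)$.

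\begin{proposition}\label{prop:cutoff}
Suppose that, for some $T\geq1$,
\begin{equation}\label{eq:hit}
\pro_\sigma(\tau\leq T)\geq1/2\qquad\text{for all }\sigma .
\end{equation}
Then $\tmix\leq C\ln n$ for $n\geq n_0(q,K,T)$. For $\varepsilon\in(0,1/4)$ and $n\geq n_0(q,K,T,\varepsilon)$,
\[
\tmix(\varepsilon)-\tmix(1-\varepsilon)\leq CT\ln(1/\varepsilon).
\]
\end{proposition}

\begin{proof}
The Markov property gives $\pro_\sigma(\tau>r)\leq2^{1-r/T}$. We apply Lemma~\ref{lem:trap} with $\delta=\delta_1$ from time $\tau$ on. For all $\sigma$ and $r\leq\sqrt n$, this yields
\[
P_r\big(\sigma,W(\delta_1)^c\big)\leq\gamma(r):=2^{1-r/T}+Ce^{-cn}.
\]
Consequently, $\pi(W(\delta_1)^c)\leq\gamma(\sqrt n)$ and
\begin{equation}\label{eq:split}
D(r+t)\leq\gamma(r)+\max_{\sigma\in W(\delta_1)}\|P_t(\sigma,\cdot)-\pi\|_{\TV}.
\end{equation}
Take $r=5T$ and $t=\kappa^{-1}\ln n$. With \eqref{eq:topi}, this proves the first claim.

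For the second claim, let $t:=\tmix(1-\varepsilon)\leq C\ln n$ and fix $\sigma\in W(\delta_1)$. Put
\[
\mu:=P_t(\sigma,\cdot),\qquad\nu:=P_{\sqrt n/2}(\sigma,\cdot).
\]
For large $n$, \eqref{eq:topi} gives $\|\nu-\pi\|_{\TV}\leq\varepsilon/4$. Hence $\|\mu-\nu\|_{\TV}\leq1-\varepsilon/2$.

Let $0\leq f\leq1$ and $h:=P_sf$, with $1\leq s\leq\sqrt n/2$. By Lemma~\ref{lem:smooth}, the variance of $h$ is at most $Ce^{-2\kappa s}$ under both $\mu$ and $\nu$. Since $\pi h=\pi f$, inequality \eqref{eq:overlap} gives
\[
|P_{t+s}f(\sigma)-\pi f|\leq|\mu h-\nu h|+\varepsilon/4\leq C\varepsilon^{-1/2}e^{-\kappa s}+\varepsilon/4 .
\]
This is at most $\varepsilon/2$ for some $s\leq C\ln(1/\varepsilon)$. Also, for large $n$ there is $r\leq CT\ln(1/\varepsilon)$ with $\gamma(r)\leq\varepsilon/2$. Now \eqref{eq:split} gives $D(t+s+r)\leq\varepsilon$.
\end{proof}

The matching lower bound is known for Glauber dynamics at bounded degree~\cite{HS07b}. We include a short proof whose constant does not depend on $d$.

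\begin{lemma}[$\bigstar$]\label{lem:lower}
If the process is reversible, then $\tmix\geq c\ln n-C$.
\end{lemma}

\subsection{Proof of Theorem~\ref{th:global}}\label{sec:globalproof}

In this proof, constants may depend on $F$.

(i) Every solution of \eqref{eq:ode} enters the open ball of radius $\delta_0/2$ around $u$. By continuity of the flow and compactness of $\Delta$, there is $T\geq1$ such that each solution lies in this ball at some time $t\leq T$. By \eqref{eq:dlambda}, we can decrease $\lambda_0$ so that the right-hand side of \eqref{eq:gronwall} is at most $\delta_0/4$ for $t\leq T$. Markov's inequality then gives \eqref{eq:hit}. Proposition~\ref{prop:cutoff} and Lemma~\ref{lem:lower} complete the proof, since $n>1/\lambda_0$ can be made as large as required.

(ii) Choose $K$ such that both equilibria are $K$-stable. Take $\delta\leq\delta_*$ so small that their two sets $W(\delta)$ are disjoint. One of these sets has stationary probability at most $1/2$. For small $\lambda_0$, the corresponding set $W(\rho\delta)$ is nonempty. By Lemma~\ref{lem:trap}, the process started there stays in $W(\delta)$ up to time $e^{cn}$ with probability at least $9/10$. Thus $D(e^{cn})\geq2/5$. \qed

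\subsection{Proof of Theorem~\ref{th:potts}}\label{sec:pottsproof}

Close to $\beta_u$, the error in \eqref{eq:drift} is too large to decide whether the chain approaches the uniform distribution. The following lemma replaces \eqref{eq:gronwall}. It holds for every $d\geq3$.

\begin{lemma}\label{lem:burnin}
Fix $q,d\geq3$, $0\leq\beta<\beta_u$ and $\delta\in(0,1)$. There are $R,T,n_0\geq1$ with the following property. Suppose that $n\geq n_0$, and that at most $\delta^2n/8$ vertices have a cycle in their ball of radius $R+1$. Then, from every initial state, the Potts Glauber dynamics visits $W(\delta)$ by time $T$ with probability at least $1/2$.
\end{lemma}

\begin{proof}
Constants in this proof depend on $q,d,\beta$, and on $R$ where indicated. For $\Lambda\subseteq V$, let $\pi_\Lambda$ denote conditional expectation under $\pi$ given the colors outside $\Lambda$. The Dirichlet form of the dynamics is
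\[
\cE(\psi,\psi)=\sum_w\|\psi-\pi_{\{w\}}\psi\|_{L^2(\pi)}^2 .
\]

\emph{Step 1: a time with small entropy production.}
Let $h_t$ be the density of the law of $\sigma(t)$ with respect to $\pi$. The relative entropy $\pi(h_t\ln h_t)$ is nonnegative, and initially at most $n(\ln q+\beta d/2)$. Its derivative is $-\cE(h_t,\ln h_t)\leq-4\cE(\sqrt{h_t},\sqrt{h_t})$. Hence there is $t\in(0,T]$ such that $h:=h_t$ and $\psi:=\sqrt h$ satisfy
\[
\cE(\psi,\psi)\leq Cn/T .
\]

\emph{Step 2: local equilibrium.}
Let $\Lambda=\Lambda_v$ be the ball of radius $R$ around $v$, so that $|\Lambda|\leq d^{R+1}$. Up to isomorphism, there are finitely many such balls with boundary conditions, and the Glauber dynamics in each is irreducible. Therefore
\[
\|\psi-\pi_\Lambda\psi\|_{L^2(\pi)}^2\leq C_R\sum_{w\in\Lambda}\|\psi-\pi_{\{w\}}\psi\|_{L^2(\pi)}^2 .
\]
The function $(\pi_\Lambda\psi)^2$ does not depend on the colors in $\Lambda$, and $\|\psi\|_{L^2(\pi)}=1$. So
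\[
\epsilon_v:=\pi|h-\pi_\Lambda h|\leq2\,\pi\big|\psi^2-(\pi_\Lambda\psi)^2\big|\leq4\|\psi-\pi_\Lambda\psi\|_{L^2(\pi)} .
\]
Each vertex lies in at most $d^{R+1}$ balls. By the Cauchy--Schwarz inequality and Step 1,
\[
\frac1n\sum_v\epsilon_v\leq C_R'/\sqrt T .
\]

\emph{Step 3: uniqueness on the tree.}
On the $d$-regular tree, let $\eta_R$ be the largest distance between $u$ and the law of the root, over all boundary conditions at depth $R+1$. For $\beta<\beta_u$ the Gibbs measure is unique, and by symmetry its root marginal is $u$. By compactness, $\eta_R\to0$.

Put $\varphi_v:=\ip{\sigma_v-u}{\alpha-u}$. Then $|\varphi_v|\leq1$ and $n^{-1}\sum_v\varphi_v=|\alpha-u|^2$. Since $\pi_\Lambda$ is self-adjoint,
\[
\pi(h\varphi_v)\leq\pi(h\,\pi_\Lambda\varphi_v)+\epsilon_v .
\]
Recoloring $\Lambda$ changes $\alpha$ by at most $2d^{R+1}/n$. If the ball of radius $R+1$ around $v$ is a tree, it follows that $\pi_\Lambda\varphi_v\leq\eta_R+2d^{R+1}/n$. For the other vertices we use $\pi_\Lambda\varphi_v\leq1$. Averaging over $v$ gives
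\[
\E_\sigma|\alpha(\sigma(t))-u|^2\leq\eta_R+\frac{2d^{R+1}}{n}+\frac{\delta^2}{8}+\frac{C_R'}{\sqrt T}.
\]
Choose first $R$, and then $T$ and $n_0$, so that each term is at most $\delta^2/8$. Markov's inequality gives $\pro_\sigma(\sigma(t)\in W(\delta))\geq1/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:potts}]
As $d\to\infty$, the formula for $\beta_c$ gives
\begin{equation}\label{eq:bc}
d\beta_c\longrightarrow b_c:=\frac{2(q-1)\ln(q-1)}{q-2}<q .
\end{equation}
The inequality is $\ln x<(x^2-1)/(2x)$ at $x=q-1>1$.

Put $b_*:=(b_c+q)/2<q$. For $b\in[0,b_*]$, the rule \eqref{eq:pottsrule} has $B=-(1-b/q)I$. Its coordinates are at least $e^{-b_*}/q$, and its first two derivatives are bounded in terms of $q$. Thus $u$ is $K$-stable with a single $K=K(q)$ for all these $b$. The constants $\lambda_0,\delta_0,\delta_1,\kappa$ of the preceding sections then depend only on $q$.

Choose $d_0$ such that $2/\sqrt d\leq\lambda_0$ and $d\beta_c\leq b_*$ for all $d\geq d_0$. By \ref{f:order}, $b=\beta d\leq b_*$ in both parts of the theorem. By \ref{f:graph}, $\lambda\leq\lambda_0$ whp.

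(i) Apply Lemma~\ref{lem:burnin} with $\delta=\delta_0$. Its hypothesis holds whp by \ref{f:graph}. It also holds for large $n$ along any sequence with diverging girth. This gives \eqref{eq:hit} with $T=T(q,d,\beta)$. The claims follow from Proposition~\ref{prop:cutoff} and Lemma~\ref{lem:lower}.

(ii) Independent uniform colors form a configuration in $W(\delta_1)$ with probability $1-o(1)$. By \ref{f:order}, whp $\pi(W(\delta_1)^c)=o(1)$. Now use \eqref{eq:topi} with $t=\kappa^{-1}\ln n$. The distance to $\pi$ does not increase afterwards.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

The closeness of local and global distributions, when it holds in every configuration, controls the linearization of a particle system as well as its drift. Stability of the meanfield ODE therefore yields logarithmic mixing on good expanders of fixed degree. For the Potts model on random regular graphs of large degree, this gives fast mixing and cutoff in the whole interval $\beta<\beta_u$.

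Three questions remain. The first is the Potts problem for $d<d_0(q)$. Lemma~\ref{lem:burnin} is valid there, so what is missing is an analog of Proposition~\ref{prop:cutoff} without the assumption that $\lambda$ is small. The second is the exact location of the cutoff. The third is a logarithmic lower bound without reversibility, which would give cutoff for every rule covered by Theorem~\ref{th:global}(i).

\appendix

\section{Confinement near a stable equilibrium}

\begin{proof}[Proof of Lemma~\ref{lem:trap}]
Let $S':=2\int_0^\infty e^{tB^*}e^{tB}dt$. Put $x:=\alpha-u$ and $Q:=\ip{x}{S'x}$. Then
\[
\ip{x}{S'Bx}=-|x|^2,\qquad c_1|x|^2\leq Q\leq c_2|x|^2,
\]
with $c_1=1/(K+1)$ and $c_2=K^3$. We have $|F(\alpha)-\alpha-Bx|\leq K|x|^2$, and $x$ jumps at rate at most $n$, by at most $\sqrt2/n$. By \eqref{eq:drift} and \eqref{eq:dlambda},
\[
LQ\leq-2|x|^2+C_2|x|^3+C_2\lambda .
\]
Set $\delta_*:=1/(2C_2)$ and $\rho:=(c_1/(2c_2))^{1/2}\leq1/2$. If $\lambda\leq\rho^2\delta^2/(2C_2)$, then $LQ\leq-\rho^2\delta^2$ whenever $\rho\delta\leq|x|\leq\delta$.

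The jumps of $nQ$ are bounded by a constant $C_3$. Let
\[
\theta:=\min\{1/C_3,\ \rho^2\delta^2/C_3^2\},\qquad Z:=e^{\theta nQ}.
\]
The inequality $e^s\leq1+s+s^2$ for $|s|\leq1$ gives
\[
LZ\leq nZ\big(\theta\,LQ+C_3^2\theta^2\big)\leq0\qquad\text{when }\rho\delta\leq|x|\leq\delta .
\]
When $|x|\leq\rho\delta$, we have $Z\leq z_0:=\exp(\theta nc_1\delta^2/2)$ and $LZ\leq(e-1)nZ\leq2nz_0$. Outside $W(\delta)$, we have $Z\geq z_0^2$.

Apply Dynkin's formula at the minimum of $t$ and the exit time from $W(\delta)$. The probability of an exit by time $t$ is at most $(1+2nt)z_0/z_0^2$. The lemma follows with
\[
c_\delta:=\min\{\theta c_1\delta^2/2,\ \rho^2\delta^2/(2C_2)\}. \qedhere
\]
\end{proof}

\section{The lower bound for reversible systems}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
Let $\chi_v$ be the indicator that $v$ has color $1$. Stationarity gives $\pi(\sigma_v=e_a)=\pi(F_a(p_v))\geq1/K$ for every $a$. Hence $\Var_\pi(\chi_v)\geq K^{-2}$. The Dirichlet form of $\chi_v$ equals $\frac12\pi(\Gamma\chi_v)\leq\frac12$. By reversibility and Jensen's inequality for the spectral measure of $\chi_v$,
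\[
\Var_\pi(P_t\chi_v)\geq K^{-2}e^{-K^2t}.
\]
Summing over $v$, we find configurations $\sigma,\sigma'$ with
\[
\sum_v\big(P_t\chi_v(\sigma)-P_t\chi_v(\sigma')\big)^2\geq nK^{-2}e^{-K^2t}.
\]
Thus there is a unit vector $(z_v)\in\R^V$ such that $h:=\sum_vz_v\chi_v$ satisfies
\[
P_th(\sigma)-P_th(\sigma')\geq K^{-1}\sqrt n\,e^{-K^2t/2}.
\]

We have $\|\nabla h\|\leq1$ everywhere. By \eqref{eq:var}, \eqref{eq:gamma} and \eqref{eq:fk}, the variance of $h$ at time $t$ is at most $Ce^{C_0t}$ from every initial state. For $t=\tmix$, the laws started from $\sigma$ and $\sigma'$ are within $1/2$ of each other in total variation. Inequality \eqref{eq:overlap} gives $\sqrt n\,e^{-K^2t/2}\leq Ce^{C_0t/2}$, as required.
\end{proof}

\section{Global stability of the meanfield Potts equation}

\begin{proof}[Proof of Corollary~\ref{cor:expander}]
At $b=b_c$, defined in \eqref{eq:bc}, the probability vector proportional to $(q-1,1,\dots,1)$ is a fixed point of \eqref{eq:pottsrule}. Hence $b_s\leq b_c<q$, and the uniform distribution is linearly stable for $b<b_s$.

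After time one, every solution of \eqref{eq:ode} stays in a compact subset of the relative interior of $\Delta$. The vector $by-\ln F(y)$ has equal coordinates, so
\[
\frac{d}{dt}\Big(\sum_ay_a\ln y_a-\frac b2|y|^2\Big)=\sum_a\big(\ln y_a-\ln F_a(y)\big)\big(F_a(y)-y_a\big)\leq0 .
\]
Equality holds only at fixed points. For $b<b_s$ the uniform distribution is the only fixed point, and LaSalle's invariance principle shows that all solutions converge to it. The dynamics is reversible, so Theorem~\ref{th:global}(i) gives the corollary.
\end{proof}

\end{document}
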